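\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
{\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}}
{\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\Lc}{\mathcal{L}^{\mathbf{c}}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\im}{\mathsf{i}}
\newcommand{\one}{\mathbf{1}}

\title{Brownian stationarity characterizes the directed landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}

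\begin{document}

\begin{abstract}
We consider continuous random directed metrics on the plane that are translation invariant, use independent randomness in disjoint time intervals and in disjoint vertical strips, and penalize long displacements by a superlinear power. We prove that if such a metric preserves Brownian motion modulo height shifts, then it is the directed landscape up to an affine change of coordinates. No scaling relation, reflection or shear symmetry, Gibbs property, moment bound or exact distribution is assumed. The $1:2:3$ exponents, the Tracy--Widom law and the Airy line ensemble are all consequences. As an application, for scaling limits of last passage percolation with arbitrary i.i.d.\ weights, being the directed landscape is equivalent to preserving a Brownian motion.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}\label{S1}

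\subsection{Introduction}\label{S1.1}
The \emph{Airy line ensemble} is an infinite family of ordered random curves that governs the edge of many models in the Kardar--Parisi--Zhang (KPZ) universality class. After a parabolic shift its curves behave locally as Brownian bridges conditioned not to meet, which is the \emph{Brownian Gibbs property} of \cite{CH14}. This property has many other solutions. Borodin and P\'ech\'e \cite{BP08} observed that the factor $e^{z^3/3}$ in the Airy kernel can be multiplied by an infinite-parameter family of meromorphic functions. Dimitrov \cite{Dim24} constructed the corresponding \emph{Airy wanderer line ensembles} and asked which global features characterize them; see also \cite{Dim25}. When there are no wanderers, Aggarwal and Huang \cite{AH25} showed that the Gibbs property and a parabolic top curve determine the ensemble up to an affine shift.

Such characterizations matter because they identify a scaling limit without computing it. The full limit in the KPZ class is the \emph{directed landscape} $\L$ of Dauvergne, Ortmann and Vir\'ag \cite{DOV22}, a random directed metric that drives the \emph{KPZ fixed point} of Matetski, Quastel and Remenik \cite{MQR21}. Whether qualitative properties single out these objects has been asked since the fixed point was proposed \cite{CQR15, MQR21}. The strongest answer known to us is due to Dauvergne and Zhang \cite{DZ24}: a directed metric with independent increments and KPZ fixed point marginals is the directed landscape. The hypotheses of both \cite{AH25} and \cite{DZ24} are strong. A Gibbs property for infinitely many curves typically comes from the RSK correspondence or the Yang--Baxter equation, and KPZ fixed point marginals already contain the Tracy--Widom laws.

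There is a much weaker Brownian property, which makes sense for any growth model. The KPZ fixed point started from a two-sided Brownian motion is again a Brownian motion at all later times, up to a random height shift. This statement involves one curve, it is purely Gaussian, and it does not mention how the profiles at different times are correlated.

In this paper we prove that this property determines the directed landscape among local random metrics. Thus it replaces the KPZ fixed point marginals in \cite{DZ24}, and it implies the Brownian Gibbs property instead of presupposing it. We do not assume scale invariance. The theorem is in the spirit of L\'evy's characterization of Brownian motion among continuous processes with stationary independent increments, where the exponent $1/2$ is also a conclusion. In the first half of the proof we attach to the metric a function $\exp(t\int^z v)$, which plays the role of the product of $e^{z^3/3}$ and the wanderer factor in \cite{BP08, Dim24}, and we show that it must be the exponential of a cubic. In the second half we show that this function determines the law of the metric.

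We note two things that are not proved here. We do not derive Brownian stationarity from the symmetries of the landscape, and we do not establish tightness or Brownian stationarity for any particular non-solvable lattice model. What the theorem shows is that, once a well-behaved limit exists, Brownian stationarity is the only distributional fact needed to identify it.

\subsection{Main results}\label{S1.2}
Let $\R^4_\uparrow=\{(x,s;y,t)\in\R^4:s<t\}$. For a function $\M$ on $\R^4_\uparrow$ and $f:\R\to[-\infty,\infty)$ we write
\begin{equation}\label{E.T}
T_{s,t}f(y)=\sup_{x\in\R}\,[f(x)+\M(x,s;y,t)],\qquad T_t=T_{0,t}.
\end{equation}
We let $\Gamma_t(x,y)$ be the closure of the set consisting of $x$, $y$ and all $z$ such that
$$\M(x,0;z,r)+\M(z,r;y,t)=\M(x,0;y,t)\quad\text{for some }r\in(0,t).$$
This is the set of positions visited by geodesics from $(x,0)$ to $(y,t)$. Throughout, $B$ is a two-sided Brownian motion with $B(0)=0$ and $\mathrm{Var}\,B(x)=2|x|$, independent of the metrics.

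\begin{definition}\label{D.local}
A \emph{local metric} is a random continuous function $\M:\R^4_\uparrow\to\R$ with the following properties.
\begin{enumerate}[label=(M\arabic*)]
\item Almost surely $\M(x,s;y,t)=\max_z[\M(x,s;z,r)+\M(z,r;y,t)]$ for all $x,y$ and $s<r<t$. There is a constant $\kappa>0$ such that almost surely, for every $b>0$,
$$\sup\left\{\M(x,s;y,t)+|x-y|^{1+\kappa}:\ -b\le s<t\le b,\ \min(|x|,|y|)\le b\right\}<\infty.$$
\item The law of $\M$ is invariant under translations of the plane. The functions $\M(\cdot,s_i;\cdot,t_i)$ are independent if the intervals $(s_i,t_i)$ are disjoint.
\item Let $t>0$ and let $I_1,\dots,I_k$ be disjoint compact intervals. On an extension of the probability space there are independent random upper semicontinuous functions $K_j:I_j^2\to[-\infty,\infty)$ such that almost surely $K_j\le\M(\cdot,0;\cdot,t)$, with equality at every $(x,y)$ for which $\Gamma_t(x,y)$ lies in the interior of $I_j$.
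\end{enumerate}
We say that $\M$ \emph{preserves Brownian motion} if $T_tB-T_tB(0)$ has the law of $B$ for every $t>0$.
\end{definition}

One should think of $K_j(x,y)$ as the best weight of a path that stays in the strip above $I_j$, so that (M3) says that disjoint strips carry independent randomness.

For $\mathbf{c}=(c_0,c_1,c_2)\in\R^2\times(0,\infty)$ define
\begin{equation}\label{E.Lc}
\Lc(x,s;y,t)=\L(x+c_1s,\,c_2s;\ y+c_1t,\,c_2t)+c_0(t-s).
\end{equation}
The following is our main result.

\begin{theorem}\label{T.main}
Let $\M$ be a local metric that preserves Brownian motion. Then $\M$ has the law of $\Lc$ for some $\mathbf{c}\in\R^2\times(0,\infty)$. Conversely, each $\Lc$ is a local metric that preserves Brownian motion.
\end{theorem}

\begin{remark}\label{R.cons}
After the change of coordinates (\ref{E.Lc}) is undone, $\M$ is therefore invariant under $1:2:3$ scaling, and $\M(0,0;0,1)$ has the GUE Tracy--Widom law. By \cite{DZ21}, its multi-path passage values form the parabolic Airy line ensemble.
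\end{remark}

\begin{remark}\label{R.sigma}
The normalization of $B$ is immaterial. If $\M$ preserves $\sigma B(x)+\beta x$ with $\sigma>0$, then Theorem \ref{T.main} applies to $\sigma^{-1}[\M(x,s;y,t)-\beta(y-x)]$.
\end{remark}

\begin{remark}
The function $-(x-y)^2/(t-s)$ is a local metric, so Brownian stationarity cannot be dropped. If $W$ is an independent Brownian motion, then $\L(x,s;y,t)+W(t)-W(s)$ satisfies all the hypotheses except (M3), so locality cannot be dropped either. The maximum in (M1) is also essential, since the KPZ equation preserves Brownian motion \cite{BG97}.
\end{remark}

Assumptions (M2) and (M3) hold automatically for limits of last passage percolation, which we now define.

\begin{definition}\label{D.lattice}
Place i.i.d.\ real weights on $\mathbb{Z}^2$. Let $G(p,q)$ be the largest weight of an up-right path from $p$ to $q$, with the first vertex excluded and with real points rounded down. Let $\sigma_N>0$, let $\lambda_N$ be linear functionals, and let $A_N$ be invertible linear maps of the plane such that $\|A_N^{-1}\|\to0$ and $A_N^{-1}$ sends both lattice steps to vectors with non-negative time coordinate. Put
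$$\M_N(p;q)=\sigma_N^{-1}[G(A_Np,A_Nq)-\lambda_N(q-p)].$$
A random continuous $\M:\R^4_\uparrow\to\R$ is a \emph{lattice limit} if it can be coupled with copies of the $\M_N$ so that the following holds almost surely. We have $\M_N\to\M$ locally uniformly, and for each $(x,s;y,t)$ the rescaled maximizing paths are precompact in the Hausdorff metric, with every limit point the graph of a continuous function on $[s,t]$.
\end{definition}

\begin{corollary}\label{C.lpp}
Let $\M$ be a lattice limit that satisfies (M1). Then $\M$ has the law of $\sigma\Lc(x,s;y,t)+\beta(y-x)$ for some $\mathbf{c}$, $\sigma>0$ and $\beta$ if and only if it preserves a Brownian motion with some drift and some positive variance.
\end{corollary}

The weight distribution and the scaling exponents in Corollary \ref{C.lpp} are arbitrary.

\subsection{Key ideas and paper outline}\label{S1.3}
Section \ref{S2} collects what we use about the directed landscape. The most important fact is Lemma \ref{L.floor}: running the landscape on a Brownian curve that lies above a floor $g$ produces a Brownian curve that lies above the evolved floor.

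In Section \ref{S3} we use the Cameron--Martin theorem and locality to derive an exact exponential identity for Brownian data with different drifts on the two half-lines. For exponential last passage percolation an identity of this kind is due to Rains \cite{Rai00} and Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS20}. It involves a single unknown function, the growth velocity $v(a)$ at slope $2a$. Second differences of $v$ are expectations of non-negative quantities, and over a short time these quantities see too small a window to detect the slope. This forces $v$ to be quadratic.

In Section \ref{S4} we bound the range of geodesics over a short time $\delta$ by comparing with stationary solutions, in the tradition of \cite{BCS06}. We then show that $v$ determines, up to a negligible error, the law of the evolved profile inside an interval given the initial profile \emph{outside} it.

Sections \ref{S5} and \ref{S6} compare $\M$ with the landscape that has the same $v$. We exchange one time step at a time. This Lindeberg strategy is used in \cite{DZ24}, and the idea of comparing two evolutions through a common invariant measure is due to Quastel and Sarkar \cite{QS23}. In each step, the past is summarized by a floor, because of Lemma \ref{L.floor}. The future is summarized by a ceiling, because $\M$ is a metric. We know nothing about the regularity of this ceiling, and we need nothing. We then perform a second exchange, in space. By Section \ref{S4}, an interval contributes an error only if the curve almost touches both the floor and the ceiling inside it. The Harris inequality shows that these two contacts repel, which makes the error per time step $o(\delta)$. The junctions between the two metrics are handled by an inclusion--exclusion over randomly placed gaps. This identifies the evolution as the KPZ fixed point, and \cite{DZ24} then identifies the metric.

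\section{The directed landscape and lattice limits}\label{S2}
This section lists the results that we quote, and proves the converse part of Theorem \ref{T.main} and the commutation relation mentioned above.

\subsection{Known results}\label{S2.1}
We use the following facts.
\begin{enumerate}[label=(L\arabic*)]
\item The directed landscape is continuous and satisfies (M1) and (M2). It is invariant under $1:2:3$ scaling, and $\L(x+as,s;y+at,t)+2a(y-x)+a^2(t-s)$ has the law of $\L$ for each $a\in\R$. See \cite[Section 10]{DOV22}; the decay in (M1), with $\kappa=1/2$, follows from Corollary 10.7 there.
\item The directed landscape is a lattice limit, with exponential weights \cite[Section 1]{DV21}.
\item For $\M=\L$ the process $T_tf$ is the KPZ fixed point started from $f$ \cite{NQR20}. It is the scaling limit of the TASEP height function and it preserves Brownian motion. For upper semicontinuous $f,g$ that are bounded above by $C(1+|x|)$ we have $\P(T_tf\le-g)=\P(T_tg\le-f)$. See \cite{MQR21}.
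\item Let $\mathrm{NW}$ be the set of functions that take rational values on a non-empty finite subset of $\mathbb{Q}$ and equal $-\infty$ elsewhere. Let $\mathcal{K}_{s,t}$, for rational $s\le t$, be random operators on $\mathrm{NW}$ that commute with the addition of rational constants and are independent over disjoint time intervals. Suppose that $g\le\mathcal{K}_{s,r}f$ implies $\mathcal{K}_{r,t}g\le\mathcal{K}_{s,t}f$, and that $\mathcal{K}_{s,t}f$ has the law of the KPZ fixed point at time $t-s$ started from $f$. Then there is a directed landscape $\L$ such that almost surely $\mathcal{K}_{s,t}f=\sup_x[f(x)+\L(x,s;\cdot,t)]$ for all rational $s<t$ and $f\in\mathrm{NW}$ \cite[Theorem 1.2]{DZ24}.
\end{enumerate}

\subsection{Two consequences}\label{S2.2}
\begin{lemma}\label{L.lattice}
Every lattice limit satisfies (M2) and (M3).
\end{lemma}
\begin{proof}
The rescaled lattice translations become dense, and passage times over separated time intervals use disjoint weights. Since $\M$ is continuous, (M2) follows.

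For (M3), define $K_{j,N}$ like $\M_N(\cdot,0;\cdot,t)$, but allow only paths whose rescaled vertices lie in the strip above $I_j$, and take the upper semicontinuous envelope. For fixed $N$ these functions are independent. They belong to the space of upper semicontinuous functions $I_j^2\to[-\infty,\infty]$, which is compact and metrizable in the hypograph topology. Let $\mathcal{C}_j$ be the closed set of functions in this space that satisfy the inequality and the equality required in (M3); it is determined by $\M$.

Every limit of maximizing paths from $(x,0)$ to $(y,t)$ takes its values in $\Gamma_t(x,y)$, by local uniform convergence. If $\Gamma_t(x,y)$ lies in the interior of $I_j$, then these paths lie in the strip for all large $N$. Hence almost surely every limit point of $K_{j,N}$ is in $\mathcal{C}_j$, and the distance from $K_{j,N}$ to $\mathcal{C}_j$ tends to zero. Any subsequential limit in law of $(\M,(\mathcal{C}_j)_j,(K_{j,N})_j)$ provides the required extension.
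\end{proof}

The metric $\Lc$ is a lattice limit by (L2), so (L1), (L3) and Lemma \ref{L.lattice} give the converse part of Theorem \ref{T.main}. Corollary \ref{C.lpp} follows from Theorem \ref{T.main}, Remark \ref{R.sigma} and Lemma \ref{L.lattice}.

From now on $T'$ denotes the operator (\ref{E.T}) for $\Lc$. Let $\m$ be the $\sigma$-finite law of $k+B$, where $k$ is distributed according to Lebesgue measure. It is invariant under horizontal and vertical translations and under $h\mapsto-h$.

\begin{lemma}\label{L.floor}
Let $g\not\equiv-\infty$ be upper semicontinuous and bounded above. For $s>0$ and measurable $F\ge0$,
\begin{equation}\label{E.floor}
\int\m(dh)\,\one\{g\le h\}\,\E[F(T'_sh)]=\int\m(dh)\,\P(T'_sg\le h)\,F(h).
\end{equation}
\end{lemma}
\begin{proof}
Translations preserve $\m$ and the order, so we may take $\Lc=\L$. Start TASEP from the Bernoulli$(1/2)$ measure. Its time reversal is TASEP with the opposite jump direction. Thus its height functions $(h_0,h_s)$ and $(-h_s,-h_0)$ have the same law modulo a common vertical shift. Both profiles are simple random walks, so after rescaling they are tight for local uniform convergence. By (L3), the pairs $(h,T'_sh)$ and $(-T'_sh,-h)$ have the same law when $h$ is distributed according to $\m$. The left side of (\ref{E.floor}) therefore equals $\int\m(dh)\,\P(T'_s(-h)\le-g)F(h)$, and the last identity in (L3) finishes the proof.
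\end{proof}

\section{The growth velocity}\label{S3}
For the rest of the paper $\M$ is a local metric that preserves Brownian motion. In this section we find the exact exponential identity and show that the growth velocity is quadratic.

Let $\Lip_\theta$ be the set of functions with $f(0)=0$ and Lipschitz constant at most $2\theta$. For such $f$ put
$$X_t[f]=T_t(B+f)(0).$$
This is an increasing and convex function of $f$. Given $\theta$, $t$ and a compact set $J$, there is a finite random $\varrho$ such that
\begin{equation}\label{E.rho}
\Gamma_t(x,y)\subset[-\varrho,\varrho]\ \text{ whenever }f\in\Lip_\theta,\ y\in J\text{ and }x\text{ is a maximizer in }T_t(B+f)(y).
\end{equation}
Indeed, the decay in (M1) first bounds $x$, and then bounds $z$ through the two terms in the definition of $\Gamma_t$. Finally, let $f_{a,b}(x)=2ax$ for $x\le0$ and $f_{a,b}(x)=2bx$ for $x\ge0$.

\subsection{An exponential identity}\label{S3.1}
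\begin{proposition}\label{P.identity}
There is a convex function $v:\R\to\R$ with $\E X_t[f_{a,a}]=tv(a)$ such that the following hold.
\begin{enumerate}
\item If $\phi\ge0$ is a measurable function of the increments on a compact interval, then for all $a,b\in\R$ and $t>0$
\begin{equation}\label{E.identity}
\E\left[e^{(a-b)X_t[f_{a,b}]}\,\phi(T_t(B+f_{a,b}))\right]=\exp\left(t\int_b^av\right)\E\,\phi(B+f_{a,b}).
\end{equation}
In particular, Brownian motion with any drift is preserved.
\item We have $|v(a)|\le C(1+|a|)^{p-1}$ for some $C>0$ and $p\geq 1$. For any such $p$ there is $C'$ such that
\begin{equation}\label{E.tail}
\E\,e^{\theta|X_t[f]|/2}\le3\exp(C't\theta^p)\quad\text{for all }t>0,\ \theta\ge1,\ f\in\Lip_\theta.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $t$ and put $Z(a,b)=\E\,e^{(a-b)X_t[f_{a,b}]}\in(0,\infty]$. We first show that $Z$ is finite, then deduce moment bounds, and then use these to obtain (\ref{E.identity}).

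\smallskip
\noindent\textbf{Step 1.} Let $h$ be the sum of $B$ and the continuous function that agrees with $f_{a,b}$ on $[-N,N]$ and is constant on either side. Its law has density
$$\Lambda(h)=\exp\left(a[h(0)-h(-N)]+b[h(N)-h(0)]-N(a^2+b^2)\right)$$
with respect to that of $B$. Let $Y_-,Y_0,Y_+$ be the values of $T_th-h$ at $-N,0,N$, and let $\phi$ be bounded. Since $\M$ preserves Brownian motion,
\begin{equation}\label{E.three}
\begin{split}
\E\,\phi(h)&=\E[\Lambda(B)\phi(B)]=\E[\Lambda(T_tB)\phi(T_tB)]\\
&=\E\left[\frac{\Lambda(T_th)}{\Lambda(h)}\phi(T_th)\right]=\E\left[e^{-aY_-+(a-b)Y_0+bY_+}\phi(T_th)\right].
\end{split}
\end{equation}

Apply (M3) to the intervals of radius $N/3$ centered at $-N,0,N$. By (\ref{E.rho}) and translation invariance, with probability tending to one, each of $Y_-$, $(Y_0,\phi(T_th))$ and $Y_+$ can be computed from the kernel and the increments of $B$ on its own interval. These three random elements are therefore asymptotically independent as $N\to\infty$. By (\ref{E.rho}) they converge in law to $X_t[f_{0,a}]$, $(X_t[f_{a,b}],\phi(T_t(B+f_{a,b})))$ and $X_t[f_{b,0}]$, respectively. Fatou's lemma with $\phi\equiv1$ gives $Z(0,a)Z(a,b)Z(b,0)\le1$. Hence $Z$ is finite everywhere.

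\smallskip
\noindent\textbf{Step 2.} For $\theta>0$ let $Z^*=\max\{Z(i\theta,j\theta):i,j\in\{-4,\dots,4\}\}\ge1$. If $f\in\Lip_{3\theta}$, then $f\le f_{4\theta,3\theta}$ on $[0,\infty)$ and $f\le f_{-3\theta,-4\theta}$ on $(-\infty,0]$. Splitting the supremum in (\ref{E.T}) accordingly,
$$\E\,e^{\theta X_t[f]}\le Z(4\theta,3\theta)+Z(-3\theta,-4\theta)\le2Z^*.$$
If $f\in\Lip_\theta$, then $\tilde f=2f_{-\theta,\theta}-f\in\Lip_{3\theta}$, and convexity gives $X_t[f]\ge2X_t[f_{-\theta,\theta}]-X_t[\tilde f]$. By the Cauchy--Schwarz inequality, $\E\,e^{-\theta X_t[f]/2}\le(Z(-\theta,\theta)\cdot2Z^*)^{1/2}$. Altogether,
\begin{equation}\label{E.Zstar}
\E\,e^{\theta|X_t[f]|/2}\le3Z^*\quad\text{for all }f\in\Lip_\theta.
\end{equation}
Since $\theta$ is arbitrary, every exponential moment of $X_t[f]$ is bounded uniformly over $f$ with a given Lipschitz constant.

\smallskip
\noindent\textbf{Step 3.} By Step 2 the integrands in (\ref{E.three}) are uniformly integrable. Letting $N\to\infty$ gives
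$$Z(0,a)Z(b,0)\,\E\left[e^{(a-b)X_t[f_{a,b}]}\phi(T_t(B+f_{a,b}))\right]=\E\,\phi(B+f_{a,b}).$$
For $\phi\equiv1$ this reads $Z(0,a)Z(a,b)Z(b,0)=1$, and taking $b=a$ shows that $Z(a,b)=Z(a,0)/Z(b,0)$. So (\ref{E.identity}) holds with $Z(a,b)$ in place of the exponential. It extends to unbounded $\phi$ by monotone convergence.

By Step 2, $\log Z(a,b)=(a-b)\E X_t[f_{a,b}]+O((a-b)^2)$ as $b\to a$, and $\E X_t[f_{a,b}]\to v_t(a):=\E X_t[f_{a,a}]$. Thus $v_t$ is the derivative of $\log Z(\cdot,0)$, and it is convex. Brownian motion with drift is preserved, so (M1) and (M2) give $v_{s+t}=v_s+v_t$. As $v_t(a)$ is measurable in $t$, we get $v_t=tv$ with $v=v_1$. This proves (1).

By (M1) there is a finite random variable $\Xi$ such that $X_1[f_{a,a+1}]\le\Xi+C(1+|a|)^{1+1/\kappa}$ for all $a$. Convexity and (\ref{E.identity}) now give
$$v(a+1/2)\le\int_a^{a+1}v=-\log\E\,e^{-X_1[f_{a,a+1}]}\le C(1+|a|)^{1+1/\kappa}-\log\E\,e^{-\Xi}.$$
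A convex function is also bounded below by a linear one. Hence $v$ has polynomial growth, and (\ref{E.tail}) follows from (\ref{E.Zstar}).
\end{proof}

\subsection{The velocity is quadratic}\label{S3.2}
We call a quantity that depends on $\delta>0$ \emph{negligible} if it is $O(\delta^q)$ as $\delta\to0$ for every $q$.

\begin{proposition}\label{P.quad}
There is $\mathbf{c}\in\R^2\times(0,\infty)$ such that $v(a)=c_2a^2+2c_1a+c_0$. In particular, (\ref{E.tail}) holds with $p=3$.
\end{proposition}
\begin{proof}
Fix $a\in\R$ and $b>0$, and let $\theta=\delta^{-1/p}$ with $\delta$ small. Define
$$D[f]=X_\delta[f+f_{b,b}]-2X_\delta[f]+X_\delta[f-f_{b,b}].$$
We have $D[f]\ge0$ by convexity, and $\E D[f_{a,a}]=\delta\,[v(a+b)-2v(a)+v(a-b)]$.

Let $f\in\Lip_{\theta/2}$. By (\ref{E.tail}), outside an event of negligible probability, we have $X_\delta[f]>-1/2$ and $X_\delta[f+\theta|\cdot|]<1/2$. In that case every $x$ with $|x|\ge1/\theta$ satisfies
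$$B(x)+f(x)+\M(x,0;0,\delta)\le X_\delta[f+\theta|\cdot|]-1<X_\delta[f],$$
so all maximizers lie in $[-1/\theta,1/\theta]$.

Let $\tilde f$ be the continuous function that agrees with $f_{a,a}$ on this interval and is constant on either side. Then $D[f_{a,a}]=D[\tilde f]$ outside an event of negligible probability. Both variables have bounded second moments, so their means differ negligibly. By the Cameron--Martin theorem,
$$\E D[\tilde f]=\E\left[D[0]\,\Lambda\right],\qquad\Lambda=\exp\left(a[B(1/\theta)-B(-1/\theta)]-2a^2/\theta\right).$$
The probability that $|\Lambda-1|>\theta^{-1/4}$ is negligible. Since $D[0]\ge0$, we conclude that
$$\left|\E D[f_{a,a}]-\E D[0]\right|\le\theta^{-1/4}\,\E D[0]+O(\delta^2).$$
Dividing by $\delta$ and letting $\delta\to0$ shows that $v(a+b)-2v(a)+v(a-b)$ does not depend on $a$. As $v$ is convex, it is a quadratic polynomial with $c_2\ge0$.

If $c_2=0$, then the convex function $a\mapsto X_1[f_{a,a}]$ has an affine mean, so it is almost surely affine. This is impossible, because it dominates $2ax+B(x)+\M(x,0;0,1)$ for every $x$.
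\end{proof}

For $\L$ the shear symmetry in (L1) gives $v(a)=a^2+v(0)$. Moreover $v(0)=0$, because $\E T_tB(0)=tv(0)$ scales like $t^{1/3}$. So the velocity of $\Lc$ is $c_2a^2+2c_1a+c_0$. From now on $\Lc$ is independent of $\M$ and $\mathbf{c}$ is given by Proposition \ref{P.quad}, so that \emph{the two metrics have the same velocity}.

\section{Short time estimates}\label{S4}
This section shows that over a short time $\delta$ both evolutions are local, and that they cannot be told apart by an observer who does not see the initial data near the region of observation. We use the scales
\begin{equation}\label{E.scales}
\ell=\delta^{0.6},\qquad\eta=\delta^{0.29},\qquad R=\lceil\delta^{-0.001}\rceil,\qquad L=24000\,R\ell.
\end{equation}
Thus $\delta^{2/3}\ll\ell\ll L\ll\eta^2$. We always assume that $\delta$ is small enough.

\subsection{Localization}\label{S4.1}
The next lemma holds for every local metric that preserves Brownian motion, and so for both $T$ and $T'$.

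\begin{lemma}\label{L.loc}
Let $f$ have Lipschitz constant at most $\delta^{-1/3}/4$ and put $h=B+f$. With probability at least $1-\exp(-\delta^{-0.03})$ the following holds for all $|y|\le1/\delta$. We have $|T_\delta h(y)-h(y)|\le\ell^{1/2}$, and $\Gamma_\delta(x,y)\subset[y-\ell/2,y+\ell/2]$ for every maximizer $x$ in $T_\delta h(y)$.
\end{lemma}
\begin{proof}
Put $\theta=\delta^{-1/3}$ and $D=\delta^{0.3}/20$. For $a\in\{-\theta,0,\theta\}$ let $k^a_s(x)=T_s(B+f_{a,a})(x)-2ax$, with $k^a_0=B$. For fixed $s$ the increments of $k^a_s$ are Brownian. For $0\le s<s+r\le\delta$ the difference $k^a_{s+r}(x)-k^a_s(x)$ has the law of $X_r[f_{a,a}]$, which has exponential tails at scale $r^{1/3}$ by (\ref{E.tail}) with $p=3$. By the standard chaining argument, the oscillation of $k^a$ over a box of height $\delta$ and width $\delta^{2/3}$ exceeds $\lambda\delta^{1/3}$ with probability at most $Ce^{-c\lambda}$.

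We claim that with the stated probability
\begin{equation}\label{E.k}
|k^a_s(x)-B(y)|\le D+\tfrac14\theta|x-y|\quad\text{for all }a\in\{-\theta,0,\theta\},\ s\in[0,\delta],\ x\in\R,\ |y|\le1/\delta.
\end{equation}
If $x$ and $y$ range over two boxes that are $i$ boxes apart, then the oscillation bound and the Gaussian tail of $B$ bound the probability of failure by $C\exp(-c\delta^{-1/30}-ci)$. Summing over $i$ and over the $O(\delta^{-5/3})$ boxes for $y$ proves the claim.

Assume (\ref{E.k}). For $0\le s<s'\le\delta$ we have $\M(x,s;z,s')\le k^a_{s'}(z)-k^a_s(x)+2a(z-x)$. Choosing the sign of $a=\pm\theta$ appropriately,
$$\M(x,s;z,s')\le-2\theta|z-x|+2D+\tfrac14\theta(|z-y|+|x-y|).$$
Also $h(x)\le h(y)+D+\frac12\theta|x-y|$. For $0<r<\delta$ these bounds and the triangle inequality give
\begin{equation}\label{E.up}
\begin{split}
h(x)+\M(x,0;y,\delta)&\le h(y)+5D-\tfrac34\theta|x-y|,\\
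h(x)+\M(x,0;z,r)+\M(z,r;y,\delta)&\le h(y)+5D-\tfrac34\theta|z-y|.
\end{split}
\end{equation}
In particular $T_\delta h(y)\le h(y)+5D$, and the same bound holds with $-f$ in place of $f$. By convexity and (\ref{E.k}) with $a=0$,
$$T_\delta h(y)\ge2T_\delta B(y)-T_\delta(B-f)(y)\ge h(y)-7D.$$
Comparing this with (\ref{E.up}) shows that $\Gamma_\delta(x,y)$ is within $16D/\theta\le\ell/2$ of $y$ for every maximizer $x$.
\end{proof}

Let $I$ be a compact interval and $K$ a kernel on $I^2$ provided by (M3) with $t=\delta$. The corresponding \emph{localized evolution} $\hat Th(y)$, $y\in I$, is $\sup_{x\in I}[h(x)+K(x,y)]$ truncated to the interval $[h(y)-\ell^{1/2},h(y)+\ell^{1/2}]$. The function $\hat Th-h$ depends only on $K$ and the increments of $h$ on $I$. On the event in Lemma \ref{L.loc},
\begin{equation}\label{E.hat}
\hat Th(y)=T_\delta h(y)\quad\text{whenever }[y-\ell,y+\ell]\subset I\text{ and }|y|\le1/\delta.
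\end{equation}

\subsection{Local agreement of the two evolutions}\label{S4.2}
Let $6\ell\le x_2-x_1\le2L$, and put $y_1=x_1+3\ell$, $y_2=x_2-3\ell$ and $I=[x_1+2\ell,x_2-2\ell]$. For a localized evolution $\hat T$ on $I$ define
$$U=\hat Th(y_1)-h(x_1),\qquad\omega=\left(\hat Th(y)-\hat Th(y_1)\right)_{y\in[y_1,y_2]},\qquad V=h(x_2)-\hat Th(y_2).$$

\begin{lemma}\label{L.agree}
Let $h=B$. The total variation distance between the laws of $(U,\omega,V)$ for $\M$ and for $\Lc$ is negligible, uniformly in $x_1,x_2$ and in the choice of kernels.
\end{lemma}
\begin{proof}
By translation we may assume $y_1=0$. Fix a measurable $\phi$ with values in $[0,1]$. For $a,b\in\mathbb{C}$ let $F(a,b)$ be the difference between the values of $\E[e^{aU+bV}\phi(\omega)]$ for the two metrics. All bounds below are uniform in $\phi$. Put $A=\ell^{-1/2}\log(1/\delta)$. Because of the truncation, $U$ and $V$ are within $\ell^{1/2}$ of Gaussian variables of variance $6\ell$. Hence $F$ is entire and
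\begin{equation}\label{E.F1}
|F(a,b)|\le\exp(C\log^2(1/\delta))\quad\text{for }|a|,|b|\le2A.
\end{equation}

\smallskip
\noindent\textbf{Step 1.} Let $a,b\in[-A,A]$ be real. We have
$$aU+bV=a[h(0)-h(x_1)]+b[h(x_2)-h(0)]+(a-b)[\hat Th(0)-h(0)]-b\,\omega(y_2).$$
By the Cameron--Martin theorem, $\E[e^{aU+bV}\phi(\omega)]$ equals
\begin{equation}\label{E.tilt}
e^{a^2|x_1|+b^2x_2}\,\E\left[e^{(a-b)\hat Th(0)}e^{-b\,\omega(y_2)}\phi(\omega)\right],\quad\text{where now }h=B+f_{a,b}.
\end{equation}
If $\hat T$ is replaced by $T_\delta$ or $T'_\delta$ in (\ref{E.tilt}), then (\ref{E.identity}) gives the same value for the two metrics, since they have the same velocity.

We estimate the effect of this replacement. As $A\ll\delta^{-1/3}$, Lemma \ref{L.loc} and (\ref{E.hat}) show that it changes the integrand with probability at most $\exp(-\delta^{-0.03})$. The prefactor in (\ref{E.tilt}) and the second moments of both integrands are at most $\exp(CA^2L)\le\exp(\delta^{-0.002})$. To see this, write $\omega(y_2)$ as a Gaussian increment of $h$ plus two values of $\hat Th-h$ or $T_\delta h-h$, and use the truncation or (\ref{E.tail}), respectively. The Cauchy--Schwarz inequality now gives
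\begin{equation}\label{E.F2}
|F(a,b)|\le\exp(-\delta^{-0.02})\quad\text{for }a,b\in[-A,A].
\end{equation}

\smallskip
\noindent\textbf{Step 2.} We use the two-constants theorem \cite[Theorem 4.3.7]{Ran95}. If a function is holomorphic and bounded by $M_1$ on the disc of radius $2A$, and bounded by $M_0\le M_1$ on $[-A,A]$, then it is bounded by $M_0^\gamma M_1^{1-\gamma}$ on the disc of radius $A$, where $\gamma>0$ is an absolute constant. Applying this first in $a$ and then in $b$, we see from (\ref{E.F1}) and (\ref{E.F2}) that $F(\im p,\im q)$ is negligible, uniformly over $p,q\in[-A,A]$.

Write $U=U_0+[B(x_1+2\ell)-B(x_1)]$ and $V=V_0+[B(x_2)-B(x_2-2\ell)]$. The two brackets are independent of each other and of $(U_0,\omega,V_0)$. Let $\mathsf{p}$ be their common Gaussian density. It follows that $|F(\im p,\im q)|\le2e^{-2\ell(p^2+q^2)}$, so the integral of $|F(\im p,\im q)|$ over $\R^2$ is negligible. By Fourier inversion, the values of
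$$\E\left[\phi(\omega)\,\mathsf{p}(u_1-U_0)\,\mathsf{p}(u_2-V_0)\right]$$
for the two metrics differ negligibly, uniformly in $\phi$ and $(u_1,u_2)$. We may therefore let $\phi$ depend on $(u_1,u_2)$ and integrate over $[-1,1]^2$. Since $(U,V)$ lies outside this square with negligible probability, the lemma follows.
\end{proof}

\section{Exchanging one time step}\label{S5}
Here we prove that exchanging $T_\delta$ and $T'_\delta$ between a floor and a ceiling costs $o(\delta)$.

Fix $\epsilon\in(0,1)$; constants may depend on it. A \emph{floor} is a random function $g=\tilde g(\cdot-\xi)+\zeta$ of the following kind. The function $\tilde g\not\equiv-\infty$ is upper semicontinuous with $\tilde g(x)/|x|\to-\infty$, the variables $\xi,\zeta$ are uniform on $[-\epsilon,\epsilon]$, and $\tilde g,\xi,\zeta$ are independent of each other and of everything else. A \emph{ceiling} is a deterministic lower semicontinuous function $u:\R\to(-\infty,\infty]$ with $u\not\equiv\infty$ and $u=\infty$ outside $[-R,R]$. All estimates in this section are uniform over floors and ceilings.

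\subsection{Double contacts are rare}\label{S5.1}
We say that a function $\psi$ has an \emph{$r$-peak} in $W$ if $\sup_W\psi\ge\sup_\R\psi-r$. Put $W_n=[nL,(n+2)L]$.

\begin{lemma}\label{L.contact}
For any floor $g$ and ceiling $u$,
$$\sum_{|n|\le2R/L}\P\left(g-B\text{ and }B-u\text{ both have a $2\eta$-peak in }W_n\right)\le\delta^{0.55}.$$
\end{lemma}
\begin{proof}
\textbf{Step 1.} Fix $n$ and write $W=W_n=[w_1,w_2]$. Let $B^\circ$ equal $B-B(w_1)$ to the left of $W$, zero on $W$, and $B-B(w_2)$ to the right of $W$. Since $\eta^2/L\ge\delta^{-0.01}$, the oscillation of $B$ on $W$ is at most $\eta$ outside an event of negligible probability. In that case $\|B-B(w_1)-B^\circ\|_\infty\le\eta$, so an $r$-peak for one of $B,B^\circ$ gives an $(r+2\eta)$-peak for the other.

Condition on $g$. The event that $g-B^\circ$ has a $4\eta$-peak in $W$ is increasing in $B^\circ$, and the event that $B^\circ-u$ has a $4\eta$-peak in $W$ is decreasing in $B^\circ$. The process $B^\circ$ consists of two independent Brownian motions running away from $W$. By the Harris inequality, applied to their increments, the two events are negatively correlated. Returning to $B$ and averaging over $g$, the $n$-th term of the sum is at most
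\begin{equation}\label{E.harris}
\P(g-B\text{ has a $6\eta$-peak in }W_n)\cdot\P(B-u\text{ has a $6\eta$-peak in }W_n)
\end{equation}
plus a negligible error.

\smallskip
\noindent\textbf{Step 2.} Let $W^+_n$ be the $\eta^2$-neighborhood of $W_n$, and let $\psi$ be either $g$ or $-u$. Let $\chi$ equal $7\eta$ on $W_n$, vanish outside $W_n^+$, and be linear in between. If $\psi+B$ has a $6\eta$-peak in $W_n$, then all maximizers of $\psi+B+\chi$ lie in $W_n^+$. Since $\int(\chi')^2=98$, the increments of $B+\chi$ have density $e^Y$ with respect to those of $B$, where $Y$ is Gaussian with bounded mean and variance. Splitting according to whether $e^Y\le R$, we get
$$\P(\psi+B\text{ has a $6\eta$-peak in }W_n)\le R\cdot\P(\text{the leftmost maximizer of }\psi+B\text{ lies in }W_n^+)$$
up to a negligible error. The same holds with $-B$ in place of $B$.

The leftmost maximizer of $g-B$ is the sum of $\xi$ and the leftmost maximizer of $\tilde g-B(\cdot+\xi)$. The latter is independent of $\xi$, because $B$ has stationary increments. So the first factor in (\ref{E.harris}) is at most $CR\eta^2$. Each point lies in at most $C\eta^2/L$ of the intervals $W_n^+$, so the second factors sum to at most $CR\eta^2/L$. The lemma follows because $R^2\eta^4/L\le C\delta^{0.559}$.
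\end{proof}

\subsection{Exchange in space}\label{S5.2}
Let $\m_R$ be the restriction of $\m$ to the event $|h(-2R)|\le R/4$. It has total mass $R/2$.

\begin{proposition}\label{P.step}
For any floor $g$ and ceiling $u$,
$$\left|\int\m_R(dh)\left[\P(g\le h,\ T_\delta h\le u)-\P(g\le h,\ T'_\delta h\le u)\right]\right|\le C\delta^{1.13}.$$
\end{proposition}

\begin{proof}
We will move an interface between $T'$ and $T$ across the window $[-R,R]$. Step 1 sets up the interpolation, Step 2 reduces one move to a switch between two gaps, and Steps 3 and 4 estimate that switch. For a random variable $Y$ write
$$\langle Y\rangle=\int\m_R(dh)\,\E[\one\{g\le h\}\,Y].$$

\smallskip
\noindent\textbf{Step 1.} Call $[6\ell i,6\ell(i+1)]$ the $i$-th \emph{cell}. Let $\tau_i$ and $\tau'_i$ be the indicators that $T_\delta h\le u$ and that $T'_\delta h\le u$ on this cell. They equal one for cells outside $[-R,R]$. For a finite set $G$ of cells, which we call \emph{gaps}, and for $j\in G$, put
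$$H(G,j)=\prod_{i<j,\ i\notin G}\tau_i\prod_{i>j,\ i\notin G}\tau'_i.$$

The $n$-th \emph{zone} $[nL,(n+1)L]$ consists of $4000$ consecutive blocks of $R$ cells. Choose one cell uniformly from each block, independently of everything else, and let $\mathcal{G}_n$ be the set of chosen cells. From now on expectations also average over these choices. Define
$$\Theta_n=\sum_{\emptyset\ne G\subset\mathcal{G}_n}(-1)^{|G|+1}H(G,\min G).$$
The signs sum to one. Hence $\Theta_n=\prod_i\tau'_i$ if the $n$-th zone lies to the left of $-R$, and $\Theta_n=\prod_i\tau_i$ if it lies to the right of $R$. It therefore suffices to bound the sum of $|\langle\Theta_{n+1}-\Theta_n\rangle|$ over the $O(R/L)$ values of $n$ with $|nL|\le R+3L$.

\smallskip
\noindent\textbf{Step 2.} For any numbers $t_i$ and any finite set $\mathcal{G}$,
\begin{equation}\label{E.incl}
\prod_{i\in\mathcal{G}}t_i=\sum_{\emptyset\ne G\subset\mathcal{G}}(-1)^{|G|+1}\prod_{i\in\mathcal{G}\setminus G}t_i+\prod_{i\in\mathcal{G}}(t_i-1).
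\end{equation}
Apply this to the factors $\tau'_i$, $i\in\mathcal{G}_{n+1}$, in each term of $\Theta_n$. The last product in (\ref{E.incl}) contributes only if the cells of zone $n+1$ with $\tau'_i=0$ are exactly the cells of $\mathcal{G}_{n+1}$. The set $\mathcal{G}_{n+1}$ is independent of the $\tau_i'$, so this has probability at most $R^{-4000}\le\delta^4$. In the same way, apply (\ref{E.incl}) to the factors $\tau_i$, $i\in\mathcal{G}_n$, in each term of $\Theta_{n+1}$. We obtain
\begin{equation}\label{E.pairs}
\langle\Theta_{n+1}-\Theta_n\rangle=\left\langle\sum_{G,G'}(-1)^{|G|+|G'|}\left[H(G\cup G',\min G')-H(G\cup G',\min G)\right]\right\rangle+O(R\delta^4),
\end{equation}
where $G$ and $G'$ run over the non-empty subsets of $\mathcal{G}_n$ and $\mathcal{G}_{n+1}$. The number of terms does not depend on $\delta$.

Condition on the chosen cells and fix $G,G'$. Let $x_1$ and $x_2$ be the centers of the cells $\min G$ and $\min G'$. The difference in square brackets in (\ref{E.pairs}) has the form $\mathsf{o}\cdot(\tau-\tau')$. Here $\tau$ and $\tau'$ are the products of the $\tau_i$ and of the $\tau'_i$ over the non-gap cells between $x_1$ and $x_2$. The factor $\mathsf{o}$ is the product of the $\tau_i$ over the non-gap cells to the left of $x_1$ and of the $\tau'_i$ over the non-gap cells to the right of $x_2$. Let $\bar h$ be obtained from $h$ by linear interpolation on $[x_1,x_2]$, and write
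\begin{equation}\label{E.split}
\one\{g\le h\}=\one\{g\le\bar h\}+\left[\one\{g\le h\}-\one\{g\le\bar h\}\right].
\end{equation}

\smallskip
\noindent\textbf{Step 3.} We show that the first term in (\ref{E.split}) makes a negligible contribution. Apply (M3), for each metric, to the three disjoint intervals
$$[-R-1,\,x_1-2\ell],\qquad[x_1+2\ell,\,x_2-2\ell],\qquad[x_2+2\ell,\,R+1].$$
Every non-gap cell is at distance at least $3\ell$ from $x_1$ and $x_2$. By (\ref{E.hat}) we may, at a negligible cost, compute $\mathsf{o}$, $\tau$ and $\tau'$ with the localized evolutions on these intervals.

After this change, $\one\{g\le\bar h\}\,\mathsf{o}$ is a function of $g$, of the two outer kernels, and of $h$ outside $(x_1,x_2)$. Moreover, $\tau$ and $\tau'$ are one and the same function of $h(x_1)$ and the triple $(U,\omega,V)$ from Lemma \ref{L.agree}, the triple being that of $\M$ and of $\Lc$, respectively. In either case
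$$h(x_2)=h(x_1)+U+\omega(y_2)+V.$$
Also, the triple is independent of $g$, of the outer kernels, of $h$ on $(-\infty,x_1]$ and of the increments of $h$ on $[x_2,\infty)$. This uses that the point $-2R$ in the definition of $\m_R$ lies to the left of $x_1$.

Integrating out all these variables, we find that the contributions of $\tau$ and of $\tau'$ are the expectations of a single function of $(U,\omega,V)$ with values in $[0,R/2]$. By Lemma \ref{L.agree} they differ negligibly.

\smallskip
\noindent\textbf{Step 4.} We turn to the second term in (\ref{E.split}). Discarding a set of negligible measure, we may assume that $|h-\bar h|\le\eta$ everywhere. By Lemma \ref{L.loc} we may also assume that $|T_\delta h-h|\le\eta$ and $|T'_\delta h-h|\le\eta$ on $[-R,R]$. Suppose that both the second term in (\ref{E.split}) and $\mathsf{o}\cdot(\tau-\tau')$ are non-zero.

Exactly one of $h,\bar h$ lies above $g$. So $g\le h$ outside $[x_1,x_2]$, and the supremum of $g-h$ over $[x_1,x_2]$ lies in $[-\eta,\eta]$. Since $\tau\ne\tau'$, the supremum of $h-u$ over the non-gap cells between $x_1$ and $x_2$ lies in $[-\eta,\eta]$. Since $\mathsf{o}=1$, we have $h-u\le\eta$ on the other non-gap cells.

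The interval $[x_1,x_2]$ and all the gaps are contained in $W_n$. It follows that $g-h$ and $h-u$ both have a $2\eta$-peak in $W_n$, and that
\begin{equation}\label{E.heights}
\left|\sup_\R(g-h)\right|\le\eta,\qquad\left|\sup_{\text{non-gap cells}}(h-u)\right|\le\eta.
\end{equation}
The peak conditions involve neither $h(-2R)$ nor $\zeta$. Given all other variables, the second condition in (\ref{E.heights}) confines $h(-2R)$ to an interval of length $2\eta$. The first then confines $\zeta$ to an interval of length $2\eta$. So the contribution of the second term in (\ref{E.split}) is at most $C\eta^2$ times the $n$-th probability in Lemma \ref{L.contact}, plus a negligible error.

Summing over $G$, $G'$ and $n$ gives the bound $C\eta^2\delta^{0.55}+O(R^2\delta^4/L)\le C\delta^{1.13}$.
\end{proof}

\section{Proof of Theorem \ref{T.main}}\label{S6}
We first sum Proposition \ref{P.step} over time to match the evolutions of Brownian data, and then pass to narrow wedges.

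\subsection{Exchange in time}\label{S6.1}
\begin{proposition}\label{P.time}
Fix $t>0$. For $\m$-almost every $h$, the functions $T_th$ and $T'_th$ have the same law.
\end{proposition}
\begin{proof}
Let $g_0$ be finite on a non-empty finite set and $-\infty$ elsewhere. Let $u$ be finite at $y_1,\dots,y_k$ and $+\infty$ elsewhere. Put $g=g_0(\cdot-\xi)+\zeta$, with $\xi,\zeta$ as in Section \ref{S5}. For $\delta=t/N$ and $0\le i\le N$ define
$$Q_i=\int\m(dh)\,\P\left(g\le h,\ T_{i\delta,t}T'_{0,i\delta}h\le u\right),$$
where an evolution over zero time is the identity. We will show that $Q_0=Q_N$. Constants may depend on $t,g_0,u,\epsilon$, but not on $i$ or $N$.

\smallskip
\noindent\textbf{Step 1.} Fix $i<N$ and put $s=i\delta$. Let $g_i$ be an independent copy of $T'_sg$. By translation invariance and (M1), it has the law of a floor. Let $u_i$ be an independent copy of
$$x\mapsto\min_j\,[u(y_j)-\M(x,s+\delta;y_j,t)],$$
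with $u_{N-1}=u$. A function lies below this minimum exactly when its image under $T_{s+\delta,t}$ lies below $u$. By Lemma \ref{L.floor} and (M2),
\begin{equation}\label{E.Q}
Q_i=\int\m(dh)\,\P(g_i\le h,\ T_\delta h\le u_i),\qquad Q_{i+1}=\int\m(dh)\,\P(g_i\le h,\ T'_\delta h\le u_i).
\end{equation}

\smallskip
\noindent\textbf{Step 2.} We show that replacing $\m$ by $\m_R$ in (\ref{E.Q}), and $u_i$ by $+\infty$ outside $[-R,R]$, costs $O(e^{-cR})$. We use (\ref{E.tail}) with $\theta=1$, which holds uniformly over times up to $t$, and the fact that both metrics preserve Brownian motion.

Let $x_*$ be a point where $g_0$ is finite. By Lemma \ref{L.floor}, the part of either integral with $h(-2R)<-R/4$ is at most
$$\int\m(dh)\,\P\left(h(x_*+\xi)\ge-C,\ T'_sh(-2R)<-R/4\right)=\E\left[\left(B(x_*+\xi)-T'_sB(-2R)-R/4+C\right)_+\right].$$
The variable $B(x_*+\xi)-T'_sB(-2R)$ is the sum of a centered Gaussian of variance $O(R)$ and a variable with a bounded exponential moment. So the right side is $O(e^{-cR})$.

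Likewise, the part with $h(-2R)>R/4$ is at most $\E[(B(-2R)-\tilde TB(y_1)-R/4+C)_+]$, where $\tilde T$ is $T_\delta$ or $T'_\delta$ followed by an independent evolution under $\M$ for time $t-s-\delta$. This is $O(e^{-cR})$ for the same reason. These bounds also show that the $Q_i$ are finite.

Finally, let $h$ be distributed according to $\m_R$ and let $\tilde h$ be $T_\delta h$ or $T'_\delta h$. Outside a set of measure $O(e^{-cR})$ we have $\tilde h(y_j)\le R/2$ for all $j$. In that case, if $\tilde h(x)>u_i(x)$ for some $|x|>R$, then $i<N-1$ and for some $j$
$$\sup_x\left[\tilde h(x)-\tilde h(y_j)+|x-y_j|+\M(x,s+\delta;y_j,t)\right]\ge R/2-C.$$
The left side has the law of $X_{t-s-\delta}[\,|\cdot|\,]$, so this too happens on a set of measure $O(e^{-cR})$.

\smallskip
\noindent\textbf{Step 3.} Proposition \ref{P.step}, applied conditionally on $u_i$, now gives $|Q_{i+1}-Q_i|\le C\delta^{1.13}$. Hence $|Q_N-Q_0|\le C\delta^{0.13}$. The left side does not depend on $N$, so it vanishes.

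Let $\epsilon\to0$. Then $\P(g\le h)\to\one\{g_0\le h\}$ for $\m$-almost every $h$. These functions are dominated by $\one\{\max_{|x-x_*|\le1}h(x)\ge-C\}$, which by (\ref{E.tail}) is integrable against both of the measures
$$\P(T_th\le u)\,\m(dh)\qquad\text{and}\qquad\P(T'_th\le u)\,\m(dh).$$
So these measures give the same finite mass to every set $\{h:g_0\le h\}$. Such sets form a $\pi$-system that generates the Borel $\sigma$-algebra and contains a sequence increasing to the whole space. The two measures are therefore equal, and $\P(T_th\le u)=\P(T'_th\le u)$ for $\m$-almost every $h$. Letting $u$ range over a countable family with rational data, and using that $T_th$ and $T_t'h$ are continuous, completes the proof.
\end{proof}

\subsection{Identification of the metric}\label{S6.2}
\begin{proof}[Proof of Theorem \ref{T.main}]
The converse part was proved in Section \ref{S2.2}. For the direct part, fix $t>0$ and a function $f$ that is finite at $x_1,\dots,x_k$ and $-\infty$ elsewhere. Put $f_n(x)=\max_j[f(x_j)-n|x-x_j|]$. For large $n$, the set of $h$ with
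$$|h-f_n|\le1/n\ \text{ on }[-n,n],\qquad h(x)\le|x|\ \text{ for }|x|\ge n$$
has positive $\m$-measure. By Proposition \ref{P.time} it contains some $h_n$ for which $T_th_n$ and $T'_th_n$ have the same law. By the continuity of the metrics and the decay in (M1), almost surely $T_th_n\to T_tf$ and $T'_th_n\to T'_tf$ pointwise. Hence $T_tf$ and $T'_tf$ have the same law.

Now undo the change of coordinates (\ref{E.Lc}) by setting
$$\M^\circ(x,s;y,t)=\M\left(x-\frac{c_1s}{c_2},\frac{s}{c_2};\ y-\frac{c_1t}{c_2},\frac{t}{c_2}\right)-\frac{c_0(t-s)}{c_2},$$
and let $\mathcal{K}_{s,t}f=\sup_x[f(x)+\M^\circ(x,s;\cdot,t)]$ for $s<t$, with $\mathcal{K}_{s,s}f=f$. By the previous paragraph, translation invariance and (L3), the function $\mathcal{K}_{s,t}f$ has the law of the KPZ fixed point at time $t-s$ for every $f\in\mathrm{NW}$. The other hypotheses of (L4) follow from (M1) and (M2). Applying (L4) to functions $f$ that are finite at a single point, we find a directed landscape that agrees with $\M^\circ$ at all rational points of $\R^4_\uparrow$. Both functions are continuous, so they agree everywhere. Thus $\M$ has the law of $\Lc$.
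\end{proof}

\end{document}
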